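\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\begin{document}

\title{The scaling limit of the one-dimensional random Schr\"odinger operator beyond the critical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study discrete one-dimensional Schr\"odinger operators on $n$ sites with potentials $v_k=\sigma_n\omega_k$, where $\sigma_n\to0$ and $n\sigma_n^2\to\infty$, and $v_k=\sigma\omega_k/k^a$, where $0<a<1/2$. The $\omega_k$ are independent with mean $0$ and variance $1$.

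We prove that the eigenvalues near a bulk energy have a Poisson limit on the scale $1/n$, and we find its intensity. In the first model this holds for every sequence $\sigma_n$ as above if the $\omega_k$ are i.i.d.\ and their law is finitely supported or has an absolutely continuous part. For general laws it holds when $\sigma_n\le(\log\log n)^{-C}$.

The proof shows that the density of states of the Anderson--Bernoulli model is absolutely continuous on any compact subset of $0<|E|<2$ for all small couplings, with no arithmetic condition.
\end{abstract}

\section{Introduction}

Let $H_n$ be the operator
\[
(H_n\psi)_k=\psi_{k-1}+\psi_{k+1}+v_k\psi_k,\qquad 1\le k\le n,\qquad \psi_0=\psi_{n+1}=0 .
\]
We treat two potentials, the {\bf vanishing model} and the {\bf decaying model}:
\[
v_k=\sigma_n\omega_k\quad(\sigma_n\to0),\qquad\qquad v_k=\sigma\omega_k/k^a\quad(0<a<1/2).
\]
The $\omega_k$ are independent with mean $0$ and variance $1$, and their squares are uniformly integrable. The last condition is automatic for i.i.d.\ variables, and it also follows from a uniform bound on third moments.

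Kritchevski, Valk\'o and Vir\'ag \cite{KVV} found the local limits of the spectrum at the critical rates $\sigma_n\asymp n^{-1/2}$ and $a=1/2$. For stronger noise a Poisson limit is expected, and \cite{Han23} records this as open in both models. We prove it here.

\subsection*{The vanishing model}

Fix $E=2\cos\kappa$ with $0<\kappa<\pi$, put $\rho=1/\sin\kappa$, and let $\Lambda_n$ be the spectrum of $\rho n(H_n-E)$. The critical limit is described by the equations
\begin{equation}\label{sde}
d\varphi^\lambda=\lambda\,dt+\sqrt\tau
\begin{cases}
d\mathcal B+\mathrm{Re}[e^{-i\varphi^\lambda}d\mathcal W],&E\ne0,\\
d\mathcal B_1+\cos\varphi^\lambda\circ d\mathcal B_2,&E=0,
\end{cases}
\qquad\varphi^\lambda(0)=0,
\end{equation}
driven by independent standard Brownian motions, with $\mathcal W$ complex. Set
\[
\chi=1\ \text{ if }E\ne0,\qquad \chi=\frac{4\sqrt2\,\pi^3}{\Gamma(1/4)^4}=1.015\ldots\ \text{ if }E=0 .
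\]
For i.i.d.\ variables, $N_\sigma$ denotes the integrated density of states of the potential $\sigma\omega_k$, and also the associated measure.

\begin{thm}[Bulk limit]\label{main}
Consider the vanishing model and let $\tau_n=n\sigma_n^2\rho^2$.
\begin{enumerate}
\item[\rm(1)] If $\tau_n\to\tau<\infty$ and $e^{2i\kappa(n+1)}\to e^{i\theta}$ along a sequence of $n$, then along this sequence $\Lambda_n\Rightarrow\{\lambda:\varphi^\lambda(1)\in\theta+2\pi\Z\}$.
\item[\rm(2)] If $\tau_n\to\infty$, then $\Lambda_n$ converges to the Poisson process of intensity $\chi/2\pi$ in each of the following cases:
\begin{enumerate}
\item[\rm(a)] $\sigma_n\le(\log\log n)^{-C_*}$, where $C_*$ is an absolute constant;
\item[\rm(b)] the $\omega_k$ are i.i.d.\ and take finitely many values;
\item[\rm(c)] the $\omega_k$ are i.i.d.\ and their law has a nonzero absolutely continuous part.
\end{enumerate}
\item[\rm(3)] If $\tau_n\to\infty$ and the $\omega_k$ are i.i.d.\ with any law, then the unfolded eigenvalues $n(N_{\sigma_n}(\mu)-N_{\sigma_n}(E))$, $\mu\in\mathrm{spec}\,H_n$, converge to the Poisson process of intensity $1$.
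\end{enumerate}
\end{thm}

Part (1) is the theorem of \cite{KVV} without the third moment assumption. The limit is the clock process for $\tau=0$, and a translate of their $\mathsf{Sch}_\tau$ for $\tau>0$ and $E\neq0$. Parts (2) and (3) are the main results. For Bernoulli, uniform or Gaussian variables, for example, the theorem covers every rate at which $\sigma_n$ can tend to zero. The value of $\chi$ at $E=0$ is the band center anomaly of the physics literature \cite{KW,DG}.

At fixed coupling, Poisson statistics are due to Minami \cite{Mi} for bounded densities and to Bourgain \cite{Bo3} for Bernoulli variables with certain algebraic couplings. Han \cite{Han26} recently proved them for all bounded i.i.d.\ potentials after unfolding. In his theorem the law of the potential does not depend on $n$, and the linear scaling requires a positive derivative of $N_\sigma$ as a hypothesis. For continuum white noise, the crossover to Poisson statistics was established by Dumaz and Labb\'e \cite{DL}. In \cite{DL2} they announce a small-disorder limit of the discrete operator on $\Z$.

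We do not prove (2) in complete generality. If $\sigma_n$ decays more slowly than in (a), then for singular laws with infinite support we obtain only (3), and we do not treat variables that are not identically distributed.

\subsection*{The density of states}

Passing from (3) to (2) requires control of $N_\sigma$ on arbitrarily short intervals.

\begin{thm}[Density of states]\label{dos}
Let the $\omega_k$ be i.i.d., and let $\cE$ be $\{0\}$ or a compact subset of $(-2,2)\setminus\{0\}$. For every $\eta>0$ there is $\sigma_0>0$ such that for $\sigma\le\sigma_0$, $E\in\cE$ and every interval $I\subset[E-\sigma_0\sigma^2,E+\sigma_0\sigma^2]$ of positive length,
\[
\Big|\log\frac{2\pi N_\sigma(I)}{\chi\rho|I|}\Big|\le\eta+\exp(-\sigma^{-c})\log\frac{\sigma^2}{|I|}.
\]
Here $c>0$ is an absolute constant. In cases {\rm(b)} and {\rm(c)} the last term can be omitted.
\end{thm}

Covering longer intervals by short ones gives the following.

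\begin{cor}\label{cor}
On a compact interval in $(-2,2)\setminus\{0\}$, and for all small $\sigma$, the function $N_\sigma$ is H\"older continuous with exponent $1-\exp(-\sigma^{-c})$. In cases {\rm(b)} and {\rm(c)} it is absolutely continuous there, and its density tends to $\rho/2\pi$ in $L^\infty$ as $\sigma\to0$.
\end{cor}

Bourgain \cite{Bo1} showed that the H\"older exponent tends to $1$ for Bernoulli variables. Hart and Vir\'ag \cite{HV} obtained the exponent $1-C\sigma$ for bounded variables. To our knowledge, absolute continuity in the Bernoulli case was known only for special algebraic couplings \cite{Bo2}.

\subsection*{The decaying model}

\begin{thm}\label{decay}
In the decaying model, for all $\sigma>0$, $0<a<1/2$ and $|E|<2$, the process $\Lambda_n$ converges to the Poisson process of intensity $\chi/2\pi$.
\end{thm}

The analogous statement was proved by Killip and Stoiciu \cite{KS} for CMV matrices with rotation invariant coefficients, and by Kotani and Nakano \cite{KN} for a continuum model driven by Brownian motion. Like these papers and \cite{KVV,Han26}, we count eigenvalues by means of a relative phase function.

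Section \ref{s:phase} introduces the phase function. Section \ref{s:local} strengthens the transfer matrix limit of \cite{KVV} to a local limit theorem. It uses Solovay--Kitaev commutators to bound a Dirichlet form, an idea found in \cite{Do,Va}, together with Nash's argument. Sections \ref{s:pp} and \ref{s:decay} prove the point process limits. Section \ref{s:ac} proves Theorem \ref{dos} in case (b). Conditioning on coarse information about a long product and using the remaining randomness for smoothing comes from Kittle \cite{Ki}, whose criterion involves a separation rate. Our oscillatory estimate follows the scheme of \cite{BD,Li}. The Appendix contains two algebraic lemmas.

\section{The phase function}\label{s:phase}

Constants $C,c>0$ may change from line to line. They depend on the laws of the $\omega_k$ and on a set $\cE\ni E$ as in Theorem \ref{dos}.

Write $\mu=E+\delta/\rho$ and $z=e^{i\kappa}$. For the solution of the eigenvalue recursion with $\psi_0=0$, $\psi_1=1$, put $\Psi_k=\psi_{k+1}-\bar z\psi_k\in\mathbb C\cong\R^2$. Then
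\[
\Psi_k=z\Psi_{k-1}+t_k\,\mathrm{Im}(z\Psi_{k-1}),\qquad t_k=\delta-\rho v_k .
\]
In these coordinates the transfer matrix $T(\mu-v_k)$, where $T(y)=\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$, is a rotation followed by a shear.

The group $G=PSL_2(\R)$ acts on the circle through the angle $x=-2\arg\Psi$, and $g'(x)=|g\Psi|^{-2}\le\|g\|^2$ for $|\Psi|=1$. Its Lie algebra $\mathfrak g$ is spanned by the vector fields $1,\cos x,\sin x$. The shear is the flow $S_t$ of $V(x)=1-\cos x$, so $x_k=S_{t_k}(x_{k-1}-2\kappa)$. The \emph{phase function} $\varphi_k=x_k+2\kappa k$ satisfies
\[
\varphi_k=e^{t_kV_k}\varphi_{k-1},\qquad V_k(x)=1-\cos(x-2\kappa k),\qquad\varphi_0=0 .
\]
We let these flows act on $\R$. The number $\mu$ is an eigenvalue exactly when $\varphi_n^\delta\in2\kappa(n+1)+2\pi\Z$.

For an interval $A$ of sites, let $g_A^\delta$ be the composition of its maps. Let $s_k$ be the standard deviation of $\rho v_k$; it is monotone in $k$. As a matrix $V_k$ is nilpotent, so $e^{tV_k}=I+tV_k$. Expanding $|(I+t_kV_k)\Psi|^2$ gives, for $|\delta|\le1$,
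\begin{equation}\label{mom}
\E\|g^\delta_A\|^2\le C\exp\Big(C\sum_{k\in A}(s_k^2+|\delta|)\Big).
\end{equation}
If $y_k$ is the image of $x$ after site $k$, and $g_{>k}$ is the composition of the later maps in $A$, then
\begin{equation}\label{der}
\partial_\delta g_A^\delta(x)=\sum_{k\in A}V_k(y_k)\,g_{>k}'(y_k).
\end{equation}
In particular $\varphi_n^\delta$ is strictly increasing in $\delta$.

Let $\Phi^{\lambda,\tau}$ be the time one map of the stochastic flow \eqref{sde}.

\begin{lem}[Diffusion limit]\label{diff}
Take a sequence of intervals $A$ with $\max_As_k\to0$ and $\sum_As_k^2\to\tau<\infty$. The energy $E$ may vary in $\cE$.
\begin{enumerate}
\item[\rm(1)] If $|\delta||A|\to0$, then $g^\delta_A\Rightarrow\Phi^{0,\tau}$ and $\|g_A^\delta\|^2$ is uniformly integrable. Here $\delta$ may depend on the site.
\item[\rm(2)] If $s_k$ is constant on $A$ and $|A|\to\infty$, then $g_A^{\lambda/|A|}\Rightarrow\Phi^{\lambda,\tau}$ jointly for finitely many $\lambda$.
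\end{enumerate}
\end{lem}

\begin{proof}
Summation by parts shows that the partial sums of $s_k^2e^{2i\kappa k}$ are $O(\max s_k^2)$. The same holds for $s_k^2e^{4i\kappa k}$ if $E\ne0$. By Lindeberg's theorem the process $\sum t_kV_k$ converges to the $\mathfrak g$-valued Brownian motion with drift that drives \eqref{sde}. The products $\prod(I+t_kV_k)$ are its discrete stochastic exponentials, so they converge as processes by \cite[Theorem 5.4]{KP}. Hence their lifts to $\R$ converge as well. Since $V_k^2=0$, the It\^o and Stratonovich forms of the limiting matrix equation coincide, and its action on the circle is \eqref{sde}.

In (1), $\E\, g_A\otimes g_A$ is the product of the matrices $I+s_k^2V_k\otimes V_k+O(|\delta|)$. By the same averaging it tends to $\E\,\Phi^{0,\tau}\otimes\Phi^{0,\tau}$. Convergence in law and of second moments gives uniform integrability.
\end{proof}

Let $f_*=1$ if $E\ne0$. If $E=0$, let $f_*$ be the multiple of $(1+\cos^2x)^{-1/2}$ with mean $1$ on the circle. The means of $(1+\cos^2x)^{-1}$ and $(1+\cos^2x)^{-1/2}$ are $2^{-1/2}$ and $\Gamma(1/4)^2(2\pi)^{-3/2}$, so in both cases $f_*^2$ has mean $\chi$.

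For $\lambda=0$ the generator of \eqref{sde} is a constant multiple of $(f_*^{-1}\partial_x)^2$. Thus the solution is a Brownian motion in the coordinate $Y=\int f_*$. Writing $\Phi=\Phi^{0,\tau}$, we see that the operator
\[
L^\tau f=\E[\Phi'\cdot f\circ\Phi]
\]
acts on $f/f_*$ by Gaussian convolution in $Y$. It therefore fixes $f_*$. For $\tau\ge1$ it contracts functions of mean zero by a fixed factor in the norm $\|f\|_*=\sup|f/f_*|$.

A \emph{cell} is an interval $A$ with $1\le\sum_As_k^2\le3$ and $\max_As_k\le2\min_As_k$. For a family of cells, $s$ denotes the largest $s_k$ on them and $d$ is an upper bound for $|\delta||A|$. In statements about cells, $s$ and $d$ are assumed small, and $o(1)$ refers to $s,d\to0$. Put $\dd x=\mathrm{dist}(x,2\pi\Z)$ and $q=0.99$. The letter $\beta$ stands for a constant less than $1$, which we increase when needed.

\begin{lem}[Contraction]\label{contr}
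If $g$ is the composition over $j$ consecutive cells, then
\[
\E\,g'(x)^q\le C\beta^j,\qquad \E\dd{gx-gy}^q\le C\beta^j\dd{x-y}^q .
\]
\end{lem}

\begin{proof}
Along the limiting flow, $Z=f_*(\Phi x)\Phi'(x)/f_*(x)$ is a positive martingale of mean $1$. Its logarithm has quadratic variation rate $\tau/2$ if $E\ne0$, and $\tau\sin^2\varphi/(1+\cos^2\varphi)$ if $E=0$. So $Z$ is not constant, and $\E Z^q<1$ uniformly in $x$ and $\tau\in[1,3]$. By Lemma \ref{diff} the same holds for a cell. These quantities multiply along cells, which gives the first bound. The second follows from the Cauchy--Schwarz inequality and the identity
\[
|\sin\tfrac{gx-gy}2|=|\sin\tfrac{x-y}2|\sqrt{g'(x)g'(y)}.\qedhere
\]
\end{proof}

\section{Convergence of the transfer matrices at small scales}\label{s:local}

Give $\mathfrak g$ a rotation invariant norm and let $B_t=\{e^Z:|Z|\le t\}$. Let $\gamma=e^{rZ_0}$, where $Z_0$ is independent of the potential and has a fixed smooth density supported in the unit ball.

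\begin{prop}[Local limit theorem]\label{llt}
There is an absolute $c>0$ with the following property. Take a sequence of cells with $s,d\to0$ and $\sum s_k^2\to\tau$, let $g$ be their maps, and put $r=\exp(-s^{-c})$. Then the density of $\gamma g$ is bounded in $L^2(G)$, and $\gamma g$ converges to $\Phi^{0,\tau}$ in total variation. In case {\rm(c)}, $g$ itself converges in total variation.
\end{prop}

\begin{proof}
Write $g=g_1\cdots g_N$, where $g_1$ belongs to the last site and $N\ge s^{-2}$. Let $h_j$ be the density of $\gamma g_1\cdots g_j$ and $n_j=\|h_j\|_2$. Let $R_a$ be the unitary operator that sends the density of $X$ to that of $Xa$. The quantity $|a|_j=\|R_ah_j-h_j\|_2$ is symmetric and subadditive in $a$.

\step1 Write $g_j=e^{tW}$, where $W$ is the relevant $V_k$, and let $\tilde t$ be an independent copy of $t$. Since $h_j=\E R_{g_j}h_{j-1}$,
\[
\E\,|e^{(t-\tilde t)W}|_{j-1}^2=2(n_{j-1}^2-n_j^2).
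\]
Uniform integrability gives $\Prob(cs\le|t-\tilde t|\le Cs)\ge c$. Also $|e^{\xi W}|_j\le|e^{\xi W}|_{j-1}$, because $e^{\xi W}$ commutes with $g_j$. Applying this at steps $j$ and $j+1$, we find elements $a,b$ as in Lemma \ref{words} of the Appendix with
\[
|a|_j+|b|_j\le Ce_j,\qquad e_j^2:=n_{j-1}^2-n_{j+1}^2 .
\]
Next, $\gamma Me^Z=\gamma e^{\mathrm{Ad}(M)Z}M$, and the first derivatives of $h_0$ have $L^2$ norm $O(r^{-5/2})$. By \eqref{mom}, $|e^Z|_j\le r$ for $|Z|\le r^4$. Apply Lemma \ref{words} at all dyadic scales between $t$ and $r^4$, and take $c=1/(12A_0+12)$ with $A_0$ from that lemma. We obtain
\begin{equation}\label{pp}
\sup_{x\in B_t}|x|_j\le C(t^{1/3}+s^{1/4})\,e_j/s+r,\qquad t\le t_0 .
\end{equation}

\step2 The average of $R_xh_j$ over $x\in B_t$ has $L^2$ norm at most $Ct^{-3/2}$. Suppose $n_j\ge\Lambda$, where $\Lambda$ exceeds a large constant $\Lambda_0$. Taking $t=C\Lambda^{-2/3}$ in \eqref{pp} gives
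\[
e_j^2\ge cs^2\Lambda^2/(\Lambda^{-4/9}+s^{1/2}).
\]
The sequence $n_j$ is nonincreasing. It therefore spends at most $2+Cs^{-2}(\Lambda^{-4/9}+s^{1/2})$ steps in $[\Lambda,2\Lambda]$. As $n_0\le Cr^{-3/2}$, there are $O(s^{-c})$ dyadic levels to sum over. Hence $n_j\le\Lambda_0$ for $j\ge N/2$, which is the $L^2$ bound.

\step3 Some $j\in(N/2,N)$ now has $e_j\le Cs$. By \eqref{pp}, the corresponding densities $h_j$ are asymptotically equicontinuous under translations. They are tight by \eqref{mom}, so they are precompact in $L^1(G)$. Along a subsequence $h_j$ converges in $L^1$ and $g_{j+1}\cdots g_N$ converges in law. Then $h_N$ converges in $L^1$, and Lemma \ref{diff} identifies the limit.

\step4 In case (c) it remains to show that $g$ and $\gamma g$ are close in total variation. Write the law of $\omega_k$ as a mixture with an absolutely continuous component. With probability as close to $1$ as we wish, one of the last $O(1)$ triples of sites is drawn entirely from this component. Condition on that triple's location and on all other variables. The matrix $M=T(y_3)T(y_2)T(y_1)$ of the triple determines
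\[
y_2=-M_{22},\qquad y_1=(M_{21}+1)/y_2,\qquad y_3=(1-M_{12})/y_2 .
\]
Moving $\gamma$ past the later factors multiplies $M$ by an element at distance $O(r)$ from the identity, with high probability. On compact subsets of $\{\omega_2\ne0\}$ we have $|y_2|\ge cs$. There the multiplication is a change of the variables $(\omega_1,\omega_2,\omega_3)$ within $O(rs^{-C})$ of the identity in $C^1$. It alters an integrable density by $o(1)$ in $L^1$.
\end{proof}

For consecutive cells with maps $g_1,g_2,\dots$, define
\[
L_if=\E[g_i'\cdot f\circ g_i],\qquad u_j=L_1\cdots L_j1=\E(g_j\cdots g_1)' .
\]
The $L_i$ preserve positivity and integrals. The function $g'$ is unimodal, so by \eqref{mom} they are uniformly bounded in the norm $\|f\|_{BV}=\sup|f|+\mathrm{Var}f$.

\begin{prop}[Mean derivative]\label{mean}
Let $\eps_s=\exp(-s^{-c})$ with a small absolute $c>0$; in case {\rm(c)} let $\eps_s=0$. Uniformly in $j$,
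\[
|u_{j+1}/u_j-1|\le C(\beta^j+\eps_s),\qquad|\log(u_j/f_*)|\le o(1)+C\beta^j+C\eps_sj .
\]
\end{prop}

\begin{proof}
Consider one cell, with operator $L$, and put $Kf=\E[\gamma'\cdot f\circ\gamma]$. Along a sequence as in Proposition \ref{llt}, uniform integrability gives $\|LKf-L^\tau f\|_\infty=o(1)\|f\|_\infty$. Moreover
\[
|Kf-f|(y)\le Cr\|f\|_\infty+C\,\mathrm{Var}(f;[y-Cr,y+Cr]).
\]
For an arc $I$ of length $O(r)$, the $L^2$ bound gives $\Prob(\|g\|\le R,\ gx\in I)\le C_Rr^{1/2}$. So the event $\|g\|\le R$ contributes at most $C_Rr^{1/2}\|f\|_{BV}$ to $L|Kf-f|$. Its complement contributes at most $C\,\E[\|g\|^2;\|g\|>R]\,\|f\|_\infty$. Letting $R$ grow slowly, we get for $f$ of mean zero
\[
\|Lf\|_*\le\beta\|f\|_*+r^{1/3}\|f\|_{BV}.
\]

Take $j_0=\lfloor c'\log(1/r)\rfloor$ with $c'$ small. Iteration shows that for $j\le j_0$
\[
|u_{j+1}-u_j|=|L_1\cdots L_j(L_{j+1}1-1)|\le C\beta^j+r^{1/4}.
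\]
For each fixed $j$, Lemma \ref{diff} gives $|u_j-f_*|\le o(1)+C\beta^j$. Summing the increments extends this to all $j\le j_0$. Since also $u_j\ge C^{-j}$ by Jensen's inequality, the claims hold in this range.

For $j>j_0$, apply the same bounds to the last $j_0$ operators:
\[
|L_{j-j_0+1}\cdots L_j(L_{j+1}1-1)|\le C\eps_s\,L_{j-j_0+1}\cdots L_j1 .
\]
The remaining operators are positive, so $|u_{j+1}-u_j|\le C\eps_su_j$. In case (c) the argument works with $r=0$ and $j_0=\infty$.
\end{proof}

\section{Convergence of the rescaled eigenvalue process}\label{s:pp}

\subsection*{The relative phase}

Let $\delta\le\delta'$, let $\ell$ bound the lengths of the cells, and put $d'=\ell(\delta'-\delta)$. Run two phases, with parameters $\delta$ and $\delta'$, through the same cells from deterministic starting points. Let $\alpha_j$ be their difference after $j$ cells.

\begin{lem}\label{rel}
We have $\E\dd{\alpha_j}^q+\E|\alpha_{j+1}-\alpha_j|\le C(\beta^j\dd{\alpha_0}^q+d'^q)$.
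\end{lem}

\begin{proof}
By \eqref{mom} and \eqref{der}, the map of one cell satisfies
\begin{equation}\label{one}
\E|g^{\delta'}(x+b)-g^\delta(x)|\le C(|b|+d').
\end{equation}
Switch from $\delta$ to $\delta'$ one cell at a time. This writes $\alpha_j$ as the propagated initial difference plus one propagated term for each cell. Subadditivity of $\dd\cdot^q$ and Lemma \ref{contr} give the bound on $\E\dd{\alpha_j}^q$. Then use \eqref{one} with $|b|=\dd{\alpha_j}$.
\end{proof}

Suppose now that $[1,n]$ consists of an initial interval of bounded length followed by $m\to\infty$ cells. We require that $s$ be small enough for Lemma \ref{contr} and that $s_k\to0$ on the last cell. Put $d=m^{-0.99}$ and $\delta_*=d/\ell$.

\begin{prop}[Poisson approximation]\label{poi}
Let $\delta_0<\dots<\delta_p$ lie in $[-\delta_*,\delta_*]$, and suppose that $\E(\varphi_n^{\delta_i}-\varphi_n^{\delta_{i-1}})\to2\pi b_i<\infty$. Then the numbers of eigenvalues corresponding to $(\delta_{i-1},\delta_i]$ converge to independent Poisson variables with means $b_i$.
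\end{prop}

\begin{proof}
\step1 Fix $\delta<\delta'$ in the window. Consider any run of $J$ cells, and let $\alpha_j^0$ be the relative phase when both phases start from the same point $x_0$. We claim that
\begin{equation}\label{block}
\E|\alpha_J-\alpha_0-\alpha^0_J|\le C(\dd{\alpha_0}^q+m^{-0.9}).
\end{equation}
In the first $C\log m$ cells, bound the increments of $\alpha$ and $\alpha^0$ separately by Lemma \ref{rel}. After that, regroup $\alpha_j-\alpha_j^0$ into two differences of phases, each with a single parameter. Lemma \ref{rel} with $d'=0$ bounds their remaining expected variation by $C/m$. This proves \eqref{block}.

Group the cells into blocks $B$ of $J\asymp\sqrt m$ cells. Put $\Delta_B=g_B^{\delta'}(0)-g^\delta_B(0)\ge0$, and let $Y_B$ be the integer nearest to $\Delta_B/2\pi$. Different blocks are independent. By Lemma \ref{rel}, $\E\dd{\Delta_B}\le Cd^q$, and the true relative phase has $\E\dd\alpha^q\le Cd^q$ at the start of each block. Hence
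\begin{equation}\label{sum}
\E\Big|\varphi_n^{\delta'}-\varphi_n^\delta-2\pi\sum_BY_B\Big|\le Cm^{1/2-0.9}\to0 .
\end{equation}

\step2 Lemma \ref{rel} gives $\E\Delta_B\le CJd^q$. Split each step as $e^{-\rho v_kV_k}e^{\delta V_k}$. The random factor is common to both phases, so it cannot carry their difference across $2\pi$. The first crossing in $B$ thus happens during a deterministic half step, with overshoot at most $4\delta_*$. It happens with probability at most $\E\Delta_B/2\pi$. Restart there, using \eqref{one} for the rest of the cell and Lemma \ref{rel} afterwards. This gives $\E(\Delta_B-2\pi)_+\le C(Jd^q)^2$. Consequently
\[
\max_B\E Y_B\to0,\qquad\sum_B\E[Y_B;Y_B\ge2]\le Cm^{3/2}d^{2q}\to0 .
\]
Define $Y_B^i$ using $(\delta_{i-1},\delta_i)$, and $Y_B$ using $(\delta_0,\delta_p)$. Then $\E|\sum_iY_B^i-Y_B|\le Cd^q$. So each vector $(Y^i_B)_i$ is zero or a unit vector, up to errors whose total mean tends to zero. By \eqref{sum} and the law of small numbers, the sums $\sum_BY_B^i$ converge to independent Poisson variables with means $b_i$.

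\step3 The eigenvalue count is the number of points of $2\kappa(n+1)+2\pi\Z$ in $(\varphi_n^\delta,\varphi_n^{\delta'}]$. It equals the integer nearest to $(\varphi_n^{\delta'}-\varphi_n^\delta)/2\pi$ unless $\dd{\varphi_n^\delta-2\kappa(n+1)}\le\dd{\varphi_n^{\delta'}-\varphi_n^\delta}$. The right side tends to zero in probability. By Lemma \ref{diff} for the last cell, every limit law of the left side is atomless. So the exception has vanishing probability.
\end{proof}

\subsection*{The intensity}

Let $y_i$ be the phase with parameter $\delta$ just before the cell $A_i$. Then $\varphi_n^{\delta'}-\varphi_n^\delta=\sum_iD_i$, where
\[
D_i=g^{\delta'}_{>i}(g_i^{\delta'}y_i)-g^{\delta'}_{>i}(g_i^\delta y_i)
\]
and $g_{>i}$ is the composition over the later cells. The initial interval contributes a term of the same form. Lemma \ref{rel} and \eqref{one} give $\E D_i\le Cd'^q$.

\begin{lem}\label{kick}
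Let $j=\lceil C\log(1/d')\rceil$ with $C$ large. Suppose $A_i$ is preceded and followed by $j$ cells, and let $s,d$ refer to these $2j+1$ cells. Then
\[
\E D_i=\chi|A_i|(\delta'-\delta)\exp\big(o(1)+O(\eps_s\log(1/d'))\big)+O(d'^2).
\]
\end{lem}

\begin{proof}
By Lemma \ref{rel}, keeping only the next $j$ cells in $g_{>i}$ changes $\E D_i$ by $O(d'^2)$. What remains is the expected integral of $u_j$ from $g_i^\delta y_i$ to $g_i^{\delta'}y_i$. Proposition \ref{mean} lets us replace $u_j$ by $f_*$, at the cost of the stated factor.

For the integral of $f_*$ use \eqref{der}, now writing $y_k$ for the phase after site $k$. Lemma \ref{diff} gives $\E[g_{>k}'\cdot f_*\circ g_{>k}]=f_*+o(1)$ within the cell. So we have to integrate
\[
\sum_{k\in A_i}\E\big[f_*(y_k)(1-\cos(y_k-2\kappa k))\big]+o(|A_i|)
\]
over the parameter interval $[\delta,\delta']$. Since $\E|y_{k+1}-y_k|\le Cs$, summation by parts shows that the cosine terms contribute $o(|A_i|)$. Apply Lemma \ref{diff} to a large fixed number of preceding cells. It shows that the law of $y_k$ modulo $2\pi$ approaches $f_*\,dx/2\pi$. Thus $\E f_*(y_k)=\chi+o(1)$.
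\end{proof}

\begin{proof}[Proof of Theorem \ref{dos}, except for the refinement in case {\rm(b)}]
Let $I$ correspond to $(\delta,\delta']$, so that $\delta'-\delta=\rho|I|$ and $d'\asymp|I|/\sigma^2$. The eigenvalue count differs from $(\varphi_n^{\delta'}-\varphi_n^\delta)/2\pi$ by at most one. Fix $\sigma$, let $n\to\infty$, and average Lemma \ref{kick} over the cells. The error $O(d'^2)$ is negligible relative to the main term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (Bulk limit)]
(1) By Lemma \ref{diff}, the increasing functions $\lambda\mapsto\varphi_n^{\lambda/n}$ converge in finite dimensional distributions to $\varphi^\lambda(1)$. The limit is continuous and strictly increasing \cite[Appendix]{KVV}. So the convergence is locally uniform and the level sets converge.

For the other parts, divide $[1,n]$ into $m\asymp\tau_n$ cells of length comparable to $\sigma_n^{-2}$.

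(2a) Take $\delta=\lambda/n$ and $\delta'=\lambda'/n$, so that $d'\asymp1/m$. If $C_*$ is large, then $\eps_s\log m\to0$. Lemma \ref{kick} applies to all but $O(\log m)$ cells, and gives $\E(\varphi_n^{\delta'}-\varphi_n^\delta)\to\chi(\lambda'-\lambda)$. Now apply Proposition \ref{poi}.

In the i.i.d.\ case, concatenate independent copies of $[1,n]$. Apply \eqref{block} to each copy, with $x_0$ its own Dirichlet phase, and let the number of copies tend to infinity. For intervals $I$ in the window this gives
\[
\E(\varphi_n^{\delta'}-\varphi_n^\delta)=2\pi nN_{\sigma_n}(I)+O(m^{-0.9}).
\]
Parts (2b) and (2c) follow from Theorem \ref{dos} and Proposition \ref{poi}.

(3) By Theorem \ref{dos}, $N_{\sigma_n}$ is continuous and strictly increasing on the window $|\delta|\le\delta_*$. Each half of the window has $nN_{\sigma_n}$-mass at least $m^{0.01-o(1)}\to\infty$. Every bounded unfolded interval therefore comes from an interval inside the window, and Proposition \ref{poi} applies.
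\end{proof}

\section{The limit theorem for the decaying model}\label{s:decay}

\begin{proof}[Proof of Theorem \ref{decay}]
Remove a large fixed number of initial sites and divide the rest into cells. The cell at site $k$ has length comparable to $k^{2a}$. Thus $\ell\asymp n^{2a}$ and $m\asymp n^{1-2a}$, and for $\delta=\lambda/n$, $\delta'=\lambda'/n$ we have $d'\asymp1/m$.

The first $2\sqrt m$ and the last $O(\log m)$ cells contain $o(n)$ sites. Together with the initial sites they contribute $O(m^{1/2-q})$ to $\sum\E D_i$. For every other cell, Lemma \ref{kick} holds with $s\le Cn^{-a/2}$. Hence $\E(\varphi_n^{\delta'}-\varphi_n^\delta)\to\chi(\lambda'-\lambda)$, and Proposition \ref{poi} finishes the proof.
\end{proof}

\section{Absolute continuity for finitely supported potentials}\label{s:ac}

In this section the $\omega_k$ are i.i.d.\ with $p$ values, $s=\rho\sigma$, and every cell has $\lceil s^{-2}\rceil$ sites. We use the angle $x_k$ in place of $\varphi_k$, which changes products only by rotations. Let $g_1,g_2,\dots$ be the \emph{inverses} of the successive cell maps, and put $w_j=g_1\cdots g_j$.

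Swapping the two coordinates conjugates $T(y)$ to $T(y)^{-1}$, and acts on the circle by the reflection $x\mapsto2\kappa-x$. So $w_j$ and $w_j^{-1}$ have the same law up to this reflection, and Lemma \ref{contr} applies to both. It follows that the law of $w_jx$ is within Wasserstein distance $C\beta^j$ of a unique stationary measure $\nu$. If $U$ is uniform, then $w_jU$ has density $u_j/2\pi$.

Fix a smooth even probability density $\zeta$ supported in $[-1,1]$, with $\zeta(0)>0$. Put $\zeta_t(x)=e^t\zeta(e^tx)$ and
\[
\nu_t=\zeta_t*\nu,\qquad F_t=\partial_t\zeta_t*\nu,\qquad a(T)^2=\int_T^{T+1}\|F_t\|_2^2\,dt .
\]

\begin{thm}\label{ac}
Let $D=2p+7$ and $M=40D$. There is $C_0$ such that, whenever $s$ and $d$ are small enough, $a(T)\le C_0T^{-M}$ for all integers $T\ge1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{dos} in case {\rm(b)}]
By Theorem \ref{ac}, $\nu_t$ converges in $L^2$ as $t\to\infty$, uniformly in $s$ and $d$. Also $\nu\to f_*dx/2\pi$ weakly as $s,d\to0$. So $\nu$ has a density $f^-/2\pi$ with $f^-\to f_*$ in $L^2$. The limit law $\nu^+$ of $x_k$ is the reflection of $\nu$, so its density $f^+/2\pi$ has the same property.

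Put $h=\delta'-\delta$ and switch the parameter one site at a time:
\[
\varphi_n^{\delta'}-\varphi_n^\delta=\sum_k\big[g^{\delta'}_{>k}(S_hx_k)-g^{\delta'}_{>k}(x_k)\big].
\]
The $k$th term has mean $2\pi\,\Prob((g^{\delta'}_{>k})^{-1}U\in[x_k,S_hx_k])$. Letting $k$ and $n-k$ tend to infinity gives
\[
N_\sigma(I)=\frac1{4\pi^2}\int_0^h\!\!\int_0^{2\pi}f^+_\delta(x)\,f^-_{\delta'}(S_yx)\,V(S_yx)\,dx\,dy=\frac h{2\pi}(\chi+o(1)).
\]
In the last step we used that $f_*^2\cos x$ has mean zero.
\end{proof}

The proof of Theorem \ref{ac} uses blocks of the potential that can be resampled while barely changing their transfer matrix. Such resampling translates the fine structure of $\nu$, and the translates cancel. We will show that a suitable block occurs except with probability $T^{-2M}$.

\subsection*{Preliminary bounds}

By \eqref{mom}, Lemma \ref{contr} and the boundedness of $\omega_k$,
\begin{equation}\label{norms}
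\E\|w_j\|^2\le C^j,\qquad\Prob(\|w_j\|^2\le e^{cj})\le Ce^{-cj},\qquad\|g_1\|^2\le e^{C/s}.
\end{equation}
Given $\eps>0$, for small $s,d$ and every arc $I$ we have
\begin{equation}\label{frost}
\Prob(w_jx\in I)\le C|I|^{1-\eps}\quad\text{for }j\ge C\log(1/|I|),\qquad\nu(I)\le C|I|^{1-\eps},
\end{equation}
with $C$ independent of $\eps$. To see this, condition on the inner cells and assume $j\asymp\log(1/|I|)$. By Lemma \ref{contr}, $w_jx$ is within $|I|$ of $w_jU$ except with probability $|I|$. By Proposition \ref{mean}, $u_j\le Ce^{C\eps_sj}$. This proves \eqref{frost}.

The same bound holds for inverses, and hence for transposes. A quadratic form $Q\neq0$ satisfies $|Q|\le r^2\|Q\|$ on at most two arcs of directions, each of length $O(r)$. So for a unit vector $v$ and $j\ge C\log(1/r)$,
\begin{equation}\label{angle}
\Prob\big(|Q(w_jv)|\le r^2\|Q\||w_jv|^2\big)+\Prob\big(|w_jv|\le r\|w_j\|\big)\le Cr^{1-\eps}.
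\end{equation}
For the second term, apply the transposed bound to the two rows of $w_j$.

Finally, Lemma \ref{sep} of the Appendix gives
\begin{equation}\label{ent}
\sup_g\Prob\big(w_\ell\in gB_{\exp(-\ell^D)}\big)\le e^{-K\ell}\quad\text{for }\ell\ge2s^{-2},\qquad K=cs^{-2}.
\end{equation}
The essential point is that $K\to\infty$ as $s\to0$.

\begin{lem}[Oscillation]\label{osc}
For each $C_1\ge6$ there is $C_2$ such that the following holds for large $J$. Let $A$ be a product of $3\lceil C_2J\rceil$ cells, $v$ a unit vector, and $x>0$. Let $Q,Q'$ be i.i.d.\ quadratic forms, independent of $A$, with $\|Q\|\le xe^{2J}$ and $\Prob(\|Q-Q'\|<xe^{-3J})\le\theta$. Then
\[
\E\Big[\big|\E(e^{iQ(Av)}\mid A)\big|^2;\ e^{6J}\le x\|A\|^2\le e^{C_1J}\Big]\le\theta+Ce^{-cJ}.
\]
\end{lem}

\begin{proof}
Split $A=A_1A_2A_3$ into equal parts. Write the singular value decomposition of $A_2$ as $\alpha ef^{\mathsf T}+\alpha^{-1}e^\perp(f^\perp)^{\mathsf T}$, and put $Y=\langle f,A_3v\rangle^2$. By \eqref{norms} and \eqref{angle}, outside an event of probability $Ce^{-cJ}$ all three norms are at most $e^{CJ}$ and
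\[
\alpha^2\ge e^{(C_1+6)J},\quad|A_1e|^2\ge e^{-J/3}\|A_1\|^2,\quad Y\ge e^{-J/3}|A_3v|^2\ge e^{-2J/3}\|A_3\|^2 .
\]
Then $Av=\alpha\langle f,A_3v\rangle A_1e$ with relative error $O(e^{-(C_1+5)J})$, and
\[
e^{-J}\|A\|^2\le\alpha^2|A_1e|^2Y\le2\|A\|^2 .
\]
The integrand lies in $[0,1]$. We may therefore replace the event in the lemma by
\[
\Theta=\big\{\log(x\alpha^2)+\lfloor\log|A_1e|^2\rfloor+\lfloor\log Y\rfloor\in[5J-2,C_1J+2]\big\}.
\]
Expanding the square, it suffices to prove $|\E[e^{iR(Av)};\Theta]|\le Ce^{-cJ}$ for each fixed form $R$ with $xe^{-3J}\le\|R\|\le xe^{3J}$.

Put $X=R(A_1e)$. On $\Theta$, outside the exceptional event, $R(Av)=\alpha^2XY+O(e^{-J})$. Given $A_2$, the variables $X$ and $Y$ are independent. Split according to the integer parts of $\log|A_1e|^2$, $\log|X|$ and $\log Y$. By \eqref{angle} we may discard the pieces on which $|X|<e^{-J}\|R\||A_1e|^2$ throughout. Up to probability $Ce^{-cJ}$, there remain $O(J^3)$ product events. On each of them $\alpha^2|X|Y$ is comparable to a number $\Lambda\in[ce^J,Ce^{(C_1+3)J}]$.

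Let primes denote independent copies given $A_2$, and set
\[
p_1(r)=\Prob(|X-X'|\le r|X'|\mid A_2),\qquad p_2(r)=\Prob(|Y-Y'|\le rY'\mid A_2).
\]
We use the double large sieve \cite[Lemma 2.4]{BI}: for positive measures $\mu_1,\mu_2$ on a fixed bounded interval and $\Lambda\ge1$,
\[
\Big|\iint e^{i\Lambda yy'}d\mu_1(y)\,d\mu_2(y')\Big|^2\le C\Lambda\prod_{i=1,2}(\mu_i\otimes\mu_i)\{|y-\tilde y|\le C/\Lambda\}.
\]
Each piece thus contributes at most $C(\Lambda\, p_1(C/\Lambda)\,p_2(C/\Lambda))^{1/2}$.

It remains to bound $p_1,p_2$ for $e^{-(C_1+4)J}\le r\le Ce^{-J}$. The directions $e$ and $f$ lie within $C\alpha^{-2}$ of a column and a row of $A_2$, respectively. For large $C_2$ they therefore satisfy \eqref{frost} at these scales.

Let $n=A_3v$ and $n'=A_3'v$. The event in $p_2$ forces $|\langle f,n\pm n'\rangle|\le r|n'|$ for one choice of sign. This confines $f$ to two arcs of length $Cr/|\sin\angle(n,n')|$. Applying \eqref{frost} to $f$ and then to $n$ gives $\E p_2(r)\le Cr^{0.98}$.

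For $p_1$, put $R_1=R\circ A_1-R\circ A_1'$, and evaluate it at the unit vector most contracted by $A_1$. By \eqref{norms} and \eqref{angle},
\[
\|R_1\|\ge\tfrac12r^{2/3}\|R\|\|A_1'\|^2
\]
except with probability $Cr^{0.16}$. The event in $p_1$ then forces $|R_1(e)|\le2r^{1/3}\|R_1\|$. Hence $\E p_1(r)\le Cr^{0.16}$.

By Markov's inequality over dyadic $r$, outside probability $Ce^{-cJ}$ we have $p_1(r)\le Cr^{0.1}$ and $p_2(r)\le Cr^{0.95}$ throughout the range. Each piece then contributes $O(\Lambda^{-0.025})$.
\end{proof}

\subsection*{Proof of Theorem \ref{ac}}

Call a word of $j$ cells \emph{tame} if all its initial segments have squared norm at most $e^{C_3j}$. By \eqref{norms} we can fix $C_3$ so that this has probability at least $1-e^{-2j}$. Take $C_1=4C_3+14$, and $C_2$ from Lemma \ref{osc}. Next choose $\eta>0$ small in terms of these constants, then $\eps$ small in terms of $\eta$, and finally $s,d$ small. Constants multiplying $J$ below do not depend on $\eta$.

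\step{1 (the initial range)} For $j'\le j\le1/\eps_s$, compare $\nu$ with $u_j$, and $u_j$ with $u_{j'}$. Proposition \ref{mean} and the bound $\|u_{j'}\|_{BV}\le C^{j'+1}$ give
\[
\|F_t\|_2\le Ce^{2t}\beta^j+C(\beta^{j'}+j\eps_s)+Ce^{-t/2}C^{j'}.
\]
Taking $j=\lceil Ct\rceil$ and $j'=\lfloor ct\rfloor$ yields $a(T)\le Ce^{-cT}+CT\eps_s$. So there is $C_0$, independent of $s$, for which the theorem holds when $T\le s^{-20D}$.

Now let $T>s^{-20D}$, and assume the bound for all smaller integers. Then $\|\nu_t\|_2\le C$ for $t\le T$. From here on, constants may depend on $C_0$. Put
\[
t_*=T^{1/(8D)},\qquad\theta=\exp(-\log^2T),\qquad t_i=(1+\eta)^i,\qquad J_i=\eta t_i .
\]

\step{2 (classes of words)} Let $\ell$ be a power of $2$ in $[t_*,t_*^2]$. Call $(\ell,i)$ \emph{admissible} if $K\ell/10\le t_i\le\ell^D$. An $(\ell,i)$-\emph{class} is a nonempty set of tame words of $\ell$ cells with two properties:
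\begin{itemize}
\item their products lie in one ball $\bar BB_{\exp(-t_i)}$;
\item no ball $gB_{\exp(-t_{i+1})}$ carries more than a fraction $\theta$ of the probability of the set.
\end{itemize}
For each admissible pair, choose a maximal disjoint family of classes, and let $q(\ell,i)$ be its total probability.

Fix $\ell$, and let $\mathcal R$ be the set of tame words lying in no chosen class. Let $m_i$ be the largest probability of the part of $\mathcal R$ in a ball of radius $e^{-t_i}$. Maximality gives $m_i\le m_{i+1}/\theta$ for admissible $i$. After the last admissible $i$, \eqref{ent} gives $m_{i+1}\le e^{-K\ell}$. At the first admissible $i$, the tame words are covered by $Ce^{C_3\ell+3K\ell/5}$ balls. There are $O(\log T)$ admissible $i$, so
\[
\Prob(\mathcal R)\le Ce^{C_3\ell-2K\ell/5}\theta^{-C\log T}\le\tfrac14,\qquad\text{and hence}\qquad\sum_iq(\ell,i)\ge\tfrac12 .
\]

Let $n_i$ be the maximum of $q(\ell,i)\lfloor J_i/\ell\rfloor$ over admissible $\ell$, attained at $\ell_i$. Since $\ell\le10t_i/K$, we have $\sum_\ell q(\ell,i)\le40n_i/(\eta K)$. There are at least $c\log T$ values of $\ell$, so $\sum_in_i\ge c\eta K\log T$. Keep one residue class of indices, chosen so that successive $t_i$ differ by a factor of at least $8$. As $K$ is large, we can arrange that over the kept indices
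\begin{equation}\label{many}
\sum_in_i\ge2M\log T .
\end{equation}
All these $t_i$ lie in $[t_*,T^{1/4}]$.

\step{3 (a stopping time)} Read $g_1,g_2,\dots$ in order, and make one trial for each kept $i$, in decreasing order of $i$. Write $J=J_i$. Trial $i$ starts when $\log\|w_j\|^2$ first reaches
\[
T-t_i-(2C_3+8)J .
\]
By \eqref{norms} the overshoot is less than $J$. The trial reads up to $\lfloor J/\ell_i\rfloor$ blocks of $\ell_i$ cells. It is \emph{regular} as long as the product read during the trial has squared norm at most $e^{C_3J}$. If it stays regular and no block lies in a chosen $(\ell_i,i)$-class, we pass to the next trial, whose starting level has not yet been reached.

Suppose instead that the trial is regular up to the beginning of a block $B$ that lies in a chosen class. Write $B=\bar Be^Z$ with $|Z|\le e^{-t_i}$, and let $P$ be the entire product before $B$. Read $3\lceil C_2J\rceil$ further cells, with product $A$. We declare \emph{success} if $A$ is tame and
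\[
\|P\bar BA\|^2\ge e^{-J}\|P\bar B\|^2\|A\|^2 .
\]
On success, let $\tau$ be the time at the end of $A$. In all other cases no further trials are made, and $\tau$ is the first time at which $\log\|w_j\|^2\ge T-t_*/2$. This level is not reached before a success, so $\tau$ is a stopping time.

Let $\tau_0<\tau$ be the first time at which $\log\|w_j\|^2\ge T/2$. By \eqref{many}, \eqref{norms} and \eqref{angle},
\begin{equation}\label{fail}
\Prob(\text{no success}\mid\cF_{\tau_0})\le2T^{-2M}.
\end{equation}

Let $\cC$ be the $\sigma$-field generated by the stopped word, except that on success only the class of $B$ is recorded. Success depends on $B$ only through its class. So, given $\cC$, the block $B$ has its original law conditioned on that class.

On success put
\[
\bar w=P\bar BA,\qquad Z^A=\mathrm{Ad}(A^{-1})Z,\qquad\tilde\nu=\E[(e^{Z^A})_*\nu\mid\cC].
\]
Otherwise put $\bar w=w_\tau$ and $\tilde\nu=\nu$. Let $X$ be the image under $w_\tau$ of an independent point of law $\nu$. By optional stopping $X$ has law $\nu$, and given $\cC$ it has law $\bar w_*\tilde\nu$.

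The number $t=T-\log\|\bar w\|^2$ lies in $[t_*/4,2T^{1/4}]$. On success $|t-t_i|\le CJ$ and $|Z^A|\le e^{-t_i+CJ}$. In particular $\tilde\nu$ satisfies the second bound in \eqref{frost}. Write $\tilde F_{t'}=\partial_{t'}\zeta_{t'}*\tilde\nu$.

\step{4 (change of scale)} Let $k=\lfloor\log\|\bar w\|^2\rfloor$. Let $x_+$ be the direction of the major axis of the image under $\bar w$ of the unit circle, and $x_-$ the most contracted direction. Divide the circle into regions indexed by $0\le j\le k$, on which $\max(\dd{y-x_-},e^{-k})\asymp e^{-j}$. On region $j$,
\[
\bar w'(y)\asymp e^{2j-k},\qquad|\bar w''/\bar w'|\le Ce^j,\qquad\dd{\bar wy-x_+}\le Ce^{j-k}.
\]
For $T'\in[T,T+1]$ set $t'=T'+\log\bar w'(y)=t+2j+O(1)$. Taylor's formula and \eqref{frost} give
\[
(\partial_{T'}\zeta_{T'}*\bar w_*\tilde\nu)(\bar wy)=\bar w'(y)^{-1}\big(\tilde F_{t'}(y)+O(e^{j-(1-\eps)t'})\big),
\]
and the error in parentheses is $O(e^{-t/2})$.

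Take expectations to recover $F_{T'}$, and split according to $k$ and $j$. Given $\cC$, the point $X$ is within $Ce^{-k}$ of $x_+$ with probability at least $1/2$. So, for fixed $k$, the probability that a given $x$ lies in the image of region $j$ is at most $2\nu(B(x,Ce^{j-k}))$, where $B(x,r)$ is the arc of radius $r$. Apply the Cauchy--Schwarz inequality at each $x$ and change variables to $(y,t')$. With $1_k$ the indicator of level $k$, this gives
\begin{equation}\label{cs}
a(T)\le C\sum_{j\le k\le T}e^{-j/2}\Big(\E\big[1_k\,W_j\,e^{k-j}\nu(B(X,Ce^{j-k}))\big]\Big)^{1/2},
\end{equation}
where
\[
W_j=\int_{|t'-t-2j|\le C}\|\tilde F_{t'}\|_2^2\,dt'+e^{-t}.
\]
By \eqref{frost}, $W_j\le Ce^{2\eps(t+2j)}$. By induction, $\E\,e^{k-j}\nu(B(X,Ce^{j-k}))\le C$. The terms with $j\ge\eta(T-k)$ therefore contribute $O(\exp(-ct_*))$ in total. We now assume $j<\eta(T-k)$.

\step{5 (the gain on success)} Take a smooth partition $\sum_I\psi_I^2=1$ by arcs $I$ of length comparable to $\Delta=e^{-t_i/2}$, with $|\psi_I'|\le C/\Delta$. Let $z_I$ be the value of the vector field $Z^A$ at the center of $I$. Near $I$, the map $e^{Z^A}$ differs from translation by $z_I$ by $O(|Z^A|\Delta)$. This translation changes $\psi_I$ by $O(|Z^A|/\Delta)$. For $|t'-t_i|\le CJ$, the bound \eqref{frost} therefore gives
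\[
\psi_I\tilde F_{t'}=\E\big[(\psi_IF_{t'})(\cdot-z_I)\mid\cC\big]+O(e^{-t_i/3})
\]
near $I$. By Plancherel's theorem,
\begin{equation}\label{planch}
\|\tilde F_{t'}\|_2^2\le\sum_I\int\big|\E(e^{i\xi z_I}\mid\cC)\big|^2\,|\widehat{\psi_IF_{t'}}(\xi)|^2\,d\xi+e^{-t_i/4}.
\end{equation}
In particular $\|\tilde F_{t'}\|_2^2\le\|F_{t'}\|_2^2+e^{-t_i/4}$. With or without success, the induction hypothesis now gives
\[
W_j\le b^2,\qquad b:=Ct_*^{-M}=CT^{-5}.
\]

Frequencies with $|\log|\xi|-t'|>J$ contribute at most $e^{-J}$ to \eqref{planch}. Indeed, the derivative of $F_{t'}$ is $O(e^{(1+\eps)t'})$, and $F_{t'}$ is the derivative of a function of size $O(e^{-(1-\eps)t'})$.

For the other frequencies, let $v$ be a unit vector representing the center of $I$. Then $\xi z_I=Q(Av)$, where $Q(n)=-2\xi\det(n,Zn)$. Put $x=e^{t'-t_i}$. The definition of a class gives the hypotheses of Lemma \ref{osc} on $Q$.

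We check the condition on $A$. On success,
\[
\big|\log\|P\bar B\|^2-(T-t_i-(2C_3+8)J)\big|\le(2C_3+1)J .
\]
Moreover $\log\|\bar w\|^2$ lies between $\log(\|P\bar B\|^2\|A\|^2)-J$ and $\log(\|P\bar B\|^2\|A\|^2)$, and $j\le2J$ if $\eta$ is small. Keeping track of the one-sided overshoot at the start of the trial, we get $e^{6J}\le x\|A\|^2\le e^{C_1J}$ for every $t'$ occurring in $W_j$.

The functions $\psi_IF_{t'}$ are deterministic. So we may average \eqref{planch} over $A$ by Lemma \ref{osc}, and then integrate over $t'$. This gives
\[
\E[1_kW_j;\ \text{success}\mid\cF_{\tau_0}]\le CT(\theta+e^{-ct_*}).
\]
Together with \eqref{fail}, this shows that $\Gamma=1_kW_j/b^2\in[0,1]$ satisfies
\begin{equation}\label{gamma}
\E[\Gamma\mid\cF_{\tau_0}]\le3T^{-2M}.
\end{equation}

\step{6 (closing the induction)} Let $\nu^\Gamma=\E[\Gamma\delta_X]$, so that $\nu^\Gamma\le\nu$. The expectation in \eqref{cs} is at most $Cb^2R$, where
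\[
R=\langle\nu_u^\Gamma,\nu_u\rangle,\qquad\nu_u^\Gamma=\zeta_u*\nu^\Gamma,\qquad u=k-j-C\in[T/2,T).
\]
Since $\|\nu_u^\Gamma\|_2^2\le R$, we have
\[
R\le\langle\nu_u^\Gamma,\nu_{T/4}\rangle+R^{1/2}\|\nu_u-\nu_{T/4}\|_2 .
\]
By induction $\|\nu_u-\nu_{T/4}\|_2\le CT^{1-M}$.

The first term is at most $C\,\E[\Gamma e^{T/4}\nu(B(X,2e^{-T/4}))]$. We can write $X=w_{\tau_0}X'$, where $X'$ has law $\nu$ and is independent of $\cF_{\tau_0}$. By \eqref{frost}, $X$ lies within $e^{-T/4}$ of an $\cF_{\tau_0}$-measurable point, except with probability $Ce^{-(1-\eps)T/4}$. The exception contributes $O(e^{-T/5})$. Using \eqref{gamma}, the first term is at most
\[
CT^{-2M}\,\E\big[e^{T/4}\nu(B(X,4e^{-T/4}))\big]+Ce^{-T/5}\le CT^{-2M}.
\]
Hence $R\le CT^{2-2M}$. There are at most $CT^2$ terms in \eqref{cs}, so
\[
a(T)\le CT^2\cdot T^{-5}\cdot T^{1-M}+Ce^{-ct_*}\le CT^{-M-2}.
\]
The constant does not depend on $s$, and $T>s^{-20D}$. For small $s$ this is at most $C_0T^{-M}$. \qed

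\section{Appendix}

\subsection*{Short words at small scales}

\begin{lem}\label{words}
Let $a=e^{sX}$ and $b=e^{sY}$, where $X=\xi V_k$, $Y=\xi'V_{k\pm1}$ and $c\le|\xi|,|\xi'|\le C$. There are $t_0>0$ and an absolute constant $A_0$ with the following property. For small $s$ and $t\le t_0$, every element of $B_t$ lies in $wB_{t/2}$ for some word $w$ in $a^{\pm1},b^{\pm1}$ of length at most
\[
Cs^{-1}t^{1/3}+Cs^{-2/3}\log^{A_0}(1/t).
\]
\end{lem}

\begin{proof}
Let $W(t)$ be the least length that suffices at scale $t$. The matrices $X,Y$ are nilpotent with different kernels. So $H=[X,Y]$, $[X,H]$ and $[Y,H]$ form a basis of $\mathfrak g$, uniformly over our choices. We use the expansion
\[
\log[e^U,e^{U'}]=[U,U']+O\big(|U||U'|(|U|+|U'|)\big).
\]

First let $K_0s^2\le t\le t_0$, with $K_0$ a large constant. For $k=\lceil t^{1/2}/s\rceil$ and $|l|\le Ck$,
\[
\log[a^k,b^l]=kls^2H+O(t^{3/2}),
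\]
and the coefficients $kls^2$ have spacing $O(t/\sqrt{K_0})$. For $k=\lceil t^{1/3}/s\rceil$ and $|l|\le Ck$,
\[
\log[a^l,[a^k,b^k]]=lk^2s^3[X,H]+O(t^{4/3}),
\]
with spacing $O(ts^{1/3})$. The same holds for $[Y,H]$. Multiplying three such words gives $W(t)\le Ct^{1/3}/s$.

Now let $t<K_0s^2$. Since $\mathfrak g$ is three dimensional and simple, every $Z$ with $|Z|\le t$ equals $[U,U']$ with $|U|,|U'|\le u:=C\sqrt t$. Approximate $e^U$ and $e^{U'}$ to precision $2^{-p_0}u$ by using the $p_0$ scales $u,u/2,\dots$ in turn. For a large absolute $p_0$, the commutator of the two words approximates $e^Z$ within $t/2$. Thus
\[
W(t)\le4\sum_{i<p_0}W(2^{-i}u).
\]
All scales on the right lie in $[t^{2/3},Cs]$, and $W\le Cs^{-2/3}$ on $[K_0s^2,Cs]$. Iteration proves the lemma with $A_0=\log(4p_0)/\log(3/2)$.
\end{proof}

\subsection*{Separation of transfer matrices}

We use two known results. Combining results of this kind to get a weak Diophantine property is an idea of Breuillard \cite{Br}.

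The first is the arithmetic Nullstellensatz \cite[Theorem 1]{KPS}. Suppose $f_1,\dots,f_r\in\Z[y_1,\dots,y_n]$ have degree at most $k$, coefficients at most $e^h$ in absolute value, and no common complex zero. Then $\sum P_if_i$ is a nonzero integer for some $P_i\in\Z[y_1,\dots,y_n]$ of degree at most $C_nk^n$, with coefficients at most $\exp(C_nk^n(h+\log r+k))$.

The second is the uniform Tits alternative \cite{Br}. There is an absolute $N_0$ such that, if $a,b\in SL_2(\mathbb C)$ generate a group that is not virtually solvable, then two words of length at most $N_0$ in $a^{\pm1},b^{\pm1}$ generate a free group of rank two.

\begin{lem}\label{sep}
Let the $\omega_k$ be i.i.d.\ with $p$ values. For small $\sigma$, $|\mu|\le5/2$ and $k\ge1/\sigma$, the product of $k$ transfer matrices lies in any given set of entrywise diameter $\exp(-k^{p+3})$ with probability at most $Ce^{-ck}$. The constants do not depend on $\sigma$ or $\mu$.
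\end{lem}

\begin{proof}
Let $y_1,\dots,y_p$ be the possible values of $\mu-\sigma\omega$, and let $\mathcal S$ be the set of words whose products lie in the given set. Regard each product as a matrix of integer polynomials in the $y_i$. Consider the entries of the differences from one fixed member of $\mathcal S$, together with $1-y_0(y_1-y_2)$. These are at most $4p^k+1$ polynomials in $p+1$ variables, of degree at most $k$ and with coefficients at most $2^{k+1}$.

Suppose they have no common zero. Evaluate the Nullstellensatz identity at the actual values, with $y_0=1/(y_1-y_2)=O(k)$. This gives $1\le\exp(Ck^{p+2}-k^{p+3})$, which is false for large $k$. So there are complex $y_i'$ with $y_1'\ne y_2'$ for which all words in $\mathcal S$ have the same product.

Put $T_i=T(y_i')$. Let $\Pi$ be the two-step averaging operator in the regular representation of the countable group generated by the $T_i$. Then $\Prob(\mathcal S)\le\|\Pi\|^{\lfloor k/2\rfloor}$.

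If a unit vector $f$ has $\|\Pi f\|^2\ge1-\eps$, then $f$ is moved by $O(\sqrt\eps)$ under $a=T_1^{-1}T_2$ and $b=T_1^{-1}aT_1$. These are nontrivial unipotents with different fixed lines, so they generate a Zariski dense subgroup. Hence $f$ is moved by $O(N_0\sqrt\eps)$ under the two generators of a free subgroup. The restriction of the representation to that subgroup is a multiple of its regular representation. Nonamenability of the free group forces $\eps\ge c$, so $\|\Pi\|\le1-c$.
\end{proof}

To deduce \eqref{ent}, take $k=\ell\lceil s^{-2}\rceil\le\ell^2$. Products of $k$ transfer matrices have norm at most $4^k$. Those lying in one ball of radius $\exp(-\ell^{2p+7})$ therefore form, up to sign, a set of entrywise diameter less than $\exp(-k^{p+3})$.

\begin{thebibliography}{99}
\bibitem{BI} E. Bombieri and H. Iwaniec, On the order of $\zeta(\frac12+it)$, \emph{Ann. Scuola Norm. Sup. Pisa} 13 (1986).
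\bibitem{Bo1} J. Bourgain, On the Furstenberg measure and density of states for the Anderson--Bernoulli model at small disorder, \emph{J. Anal. Math.} 117 (2012).
\bibitem{Bo2} J. Bourgain, An application of group expansion to the Anderson--Bernoulli model, \emph{Geom. Funct. Anal.} 24 (2014).
\bibitem{Bo3} J. Bourgain, On the local eigenvalue spacings for certain Anderson--Bernoulli Hamiltonians, preprint (2013).
\bibitem{BD} J. Bourgain and S. Dyatlov, Fourier dimension and spectral gaps for hyperbolic surfaces, \emph{Geom. Funct. Anal.} 27 (2017).
\bibitem{Br} E. Breuillard, Heights on $SL_2$ and free subgroups, in \emph{Geometry, Rigidity, and Group Actions}, Univ. Chicago Press (2011); and A strong Tits alternative, arXiv:0804.1395.
\bibitem{DG} B. Derrida and E. Gardner, Lyapounov exponent of the one dimensional Anderson model: weak disorder expansions, \emph{J. Physique} 45 (1984).
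\bibitem{Do} D. Dolgopyat, On mixing properties of compact group extensions of hyperbolic systems, \emph{Israel J. Math.} 130 (2002).
\bibitem{DL} L. Dumaz and C. Labb\'e, Localization crossover for the continuous Anderson Hamiltonian in 1-d, \emph{Invent. Math.} 235 (2024).
\bibitem{DL2} L. Dumaz and C. Labb\'e, The 1d stochastic Dirac operator, arXiv:2611.25233.
\bibitem{Han23} Y. Han, More scaling limits for 1d random Schr\"odinger operators with critically decaying and vanishing potentials, arXiv:2305.08205.
\bibitem{Han26} Y. Han, Poisson statistics for one-dimensional Anderson--Bernoulli Schr\"odinger operators, arXiv:2610.21268.
\bibitem{HV} E. Hart and B. Vir\'ag, H\"older continuity of the integrated density of states in the one-dimensional Anderson model, arXiv:1506.06385.
\bibitem{KW} M. Kappus and F. Wegner, Anomaly in the band centre of the one-dimensional Anderson model, \emph{Z. Phys. B} 45 (1981).
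\bibitem{KS} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, \emph{Duke Math. J.} 146 (2009).
\bibitem{Ki} S. Kittle, Absolutely continuous Furstenberg measures, preprint (2023).
\bibitem{KN} S. Kotani and F. Nakano, Poisson statistics for 1d Schr\"odinger operators with random decaying potentials, arXiv:1605.02416.
\bibitem{KPS} T. Krick, L. M. Pardo and M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, \emph{Duke Math. J.} 109 (2001).
\bibitem{KVV} E. Kritchevski, B. Valk\'o and B. Vir\'ag, The scaling limit of the critical one-dimensional random Schr\"odinger operator, \emph{Comm. Math. Phys.} 314 (2012).
\bibitem{KP} T. Kurtz and P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, \emph{Ann. Probab.} 19 (1991).
\bibitem{Li} J. Li, Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
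\bibitem{Mi} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{Va} P. Varj\'u, Random walks in compact groups, \emph{Doc. Math.} 18 (2013).
\end{thebibliography}

\end{document}
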